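# Convex Polytopes for Pipe Dreams, with Applications to Counting and Sampling Reduced Words

Claude

*Autonomous unpublished manuscript*

## Abstract

The Schubert polynomial of a permutation $u$ is a weighted count of the reduced pipe dreams of $u$. This paper constructs a convex polytope whose volume is the value of that polynomial at a given positive point, up to an explicit factor. Membership in the polytope can be decided in polynomial time. We deduce fully polynomial randomized approximation schemes for the nonnegative evaluations of all Schubert polynomials and for the number of reduced words of any permutation. Lastly, we show that a uniformly random reduced word or reduced pipe dream of any permutation can be generated exactly in expected polynomial time.

# Introduction

Given a permutation $u\in S_n$, can one estimate the number of its "reduced words" in polynomial time, and can one generate such a word uniformly at random? The same questions arise for "reduced pipe dreams", whose number is the Schubert specialization $\mathfrak S_u(1,\dots,1)$ studied in [St2] and [APP]. Determinants and hook formulas give answers for special permutations. To our knowledge the questions have remained open for general $u$. We answer them affirmatively.

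There are three chapters. Chapter 1 fixes notation and states the published results that we use.

Chapter 2 concerns the nonnegative integer matrices that vanish on some reduced pipe dream of $u$. They are the lattice points of a union of orthants, one orthant for each pipe dream. We identify these matrices with certain "Demazure tableaux" and then change coordinates. In Proposition 2.4.2 the union becomes a single convex cone. Theorem 2.5.1 expresses the Schubert polynomial as the volume of a truncation of this cone.

Chapter 3 applies the volume algorithm of Dyer, Frieze and Kannan to that truncation. The counting results are Propositions 3.3.1 and 3.3.2. Theorem 3.6.1 combines them with the sampling results.

# Chapter 1. Background

## 1.1 Introduction

Nothing in this chapter is new. Throughout, $[n]=\{1,\dots,n\}$, permutations are composed as functions, and $s_i$ is the transposition of $i$ and $i+1$. The longest element of $S_n$ is $w_0$. We fix $u\in S_n$ and write $\ell=\ell(u)$ for its number of inversions.

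## 1.2 Reduced Words and Pipe Dreams

A *reduced word* for $u$ is a sequence $(a_1,\dots,a_\ell)$ with $u=s_{a_1}\cdots s_{a_\ell}$. Let $\mathrm{Red}(u)$ be the set of these words.

We index cells by (row, column). Given $P\subseteq\{(i,j): i+j\le n\}$, read its rows from top to bottom, each from right to left, recording $i+j-1$ for the cell $(i,j)$. If the result is in $\mathrm{Red}(u)$, then $P$ is a *reduced pipe dream* for $u$. Let $\mathcal P(u)$ be the set of these. When crossings are drawn in the cells of $P$ and pairs of elbows in all other cells, the pipe entering row $i$ from the west exits column $u(i)$ to the north.

The *double Schubert polynomial* is given by [BB, FK]
$$\mathfrak S_u(x;y)=\sum_{P\in\mathcal P(u)}\ \prod_{(i,j)\in P}(x_i-y_j).$$
Setting $y=0$ gives the ordinary Schubert polynomial. We will need Macdonald's identity [Mac, (6.11)]:

**Theorem 1.2.1.** $\displaystyle |\mathcal P(u)|=\frac1{\ell!}\sum_{(a_1,\dots,a_\ell)\in\mathrm{Red}(u)}a_1\cdots a_\ell .$

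## 1.3 Antidiagonals

An *antidiagonal* of size $m$ is a set of cells $(i_1,j_1),\dots,(i_m,j_m)$ with $i_1>\dots>i_m$ and $j_1<\dots<j_m$. Set $\rho_{pq}:=|\{i\le p: u(i)\le q\}|$. Let $\mathcal M_u$ be the set of $n\times n$ nonnegative integer matrices that vanish on at least one $P\in\mathcal P(u)$. The following is part of Theorem B of Knutson and Miller [KM]:

**Theorem 1.3.1.** *A nonnegative integer matrix $A$ lies in $\mathcal M_u$ if and only if, for all $p,q\in[n]$, every antidiagonal of nonzero entries of $A$ within $[p]\times[q]$ has size at most $\rho_{pq}$.*

The set $\mathcal M_{w_0}$ consists of the matrices that vanish whenever $i+j\le n$.

## 1.4 Right Keys and Demazure Tableaux

Tableaux are semistandard and drawn in English notation. For a permutation $w$ and a partition $\lambda$, let $Y_\lambda(w)$ be the tableau of shape $\lambda$ whose columns of height $p$ have entries $w(1),\dots,w(p)$. Let $R(T)$ be the *right key* of a tableau $T$ [LS]. The set of *Demazure tableaux* $\mathcal D_\lambda(w)$ consists of the $T$ of shape $\lambda$ with $R(T)\le Y_\lambda(w)$ entrywise.

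We compute right keys with the scanning method of Willis [Wi]. The *earliest weakly increasing subsequence* of a word starts with its first letter. It then repeatedly takes the next letter that is at least as large as the last one taken.

**Theorem 1.4.1.** *Discard the columns of $T$ to the left of column $c$. Among the bottom entries of the remaining columns, read from left to right, remove the earliest weakly increasing subsequence. Repeat until nothing remains. The last terms of the removed subsequences are the entries of column $c$ of $R(T)$.*

## 1.5 String Polytopes

Read the rows of a tableau from bottom to top, each from left to right. Regard each $m+1$ as "(" and each $m$ as ")", and match the brackets. The crystal operator $e_m$ changes the leftmost unmatched $m+1$ to $m$. Its partial inverse $f_m$ changes the rightmost unmatched $m$ to $m+1$. Each operator is undefined if there is no such letter.

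Fix a reduced word $\mathbf i=(i_1,\dots,i_N)$ for $w$. Given $T$, apply $e_{i_1}$ as many times as possible, then $e_{i_2}$ as many times as possible, and so on. The list of the $N$ numbers of applications is the $\mathbf i$-*string* of $T$. Let $T_\lambda$ be the tableau whose $i$th row contains only $i$'s, for every $i$.

Part (i) below comes from [LS] and [Ka]. Part (ii) comes from [Li, Section 1]; see also [BZ].

**Theorem 1.5.1.**

(i) *A tableau of shape $\lambda$ lies in $\mathcal D_\lambda(w)$ if and only if this process ends at $T_\lambda$.*

(ii) *There is a rational convex polytope $\Delta_{\mathbf i}(\lambda)\subset\mathbb R^N$ such that, for every integer $L\ge1$, the $\mathbf i$-strings of the tableaux in $\mathcal D_{L\lambda}(w)$ are exactly the integer points of $L\Delta_{\mathbf i}(\lambda)$.*

## 1.6 Randomized Approximation

Algorithms use fair random bits, and rational numbers are written in binary. A *fully polynomial randomized approximation scheme* (FPRAS) for a quantity $Z$ receives an instance and $\varepsilon\in(0,1)$. It runs in time polynomial in the size of the instance and in $1/\varepsilon$. With probability at least $3/4$ it returns a number in $[(1-\varepsilon)Z,(1+\varepsilon)Z]$.

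**Theorem 1.6.1** [DFK]. *There is an FPRAS for the volume of a convex body in $\mathbb R^d$ that is specified by a rational ball inside it, a rational ball containing it, and a membership oracle for rational points. The dimension $d$ is part of the input.*

# Chapter 2. A Convex Polytope Whose Volume Is a Schubert Polynomial

## 2.1 Introduction

In Section 2.2 we define a change of coordinates $\Phi$ on $\mathcal M_u$ directly in terms of matrices. In Section 2.3 we translate matrices into tableaux. This translation is used in Section 2.4 to prove that the image of $\Phi$ is the set of lattice points of a convex cone. The volume formula follows in Section 2.5.

## 2.2 A Description of the Change of Coordinates

Let $A$ be an $n\times n$ nonnegative integer matrix, and let $|A|$ be the sum of its entries. Fix $j\in[n-1]$. As $i$ runs from $n$ down to $1$, write $A_{i,j+1}$ copies of ")" followed by $A_{ij}$ copies of "(". Match the brackets.

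The operator $E_j$ moves one unit from column $j$ to column $j+1$, in the row of the leftmost unmatched "(". Its partial inverse $F_j$ moves one unit from column $j+1$ to column $j$, in the row of the rightmost unmatched ")". Both operators preserve row sums.

Fix a reduced word $(j_1,\dots,j_k)$ for $uw_0$, so that $k=\binom n2-\ell$. Given $A\in\mathcal M_u$, set $A^{(0)}:=A$. For $1\le r\le k$, let $t_r$ be the largest number of times that $E_{j_r}$ can be applied to $A^{(r-1)}$, and let $A^{(r)}$ be the result. Define
$$\Phi(A):=(t_1,\dots,t_k,\,A^{(k)}).$$
This map is injective, since $A=F_{j_1}^{t_1}\cdots F_{j_k}^{t_k}A^{(k)}$.

Let $\mathbb B$ be the space of real $n\times n$ matrices that vanish whenever $i+j\le n$. We will see that $A^{(k)}\in\mathbb B$. We identify $\mathbb R^k\times\mathbb B$ with $\mathbb R^d$, where
$$d:=k+\binom{n+1}2=n^2-\ell .$$

**Example.** Let $u=132$. Its reduced pipe dreams are $\{(1,2)\}$ and $\{(2,1)\}$, so $\mathcal M_u$ is defined by the nonconvex condition $A_{12}A_{21}=0$. Here $(j_1,j_2)=(1,2)$. Write $A^{(2)}=(b_{ij})$. The image of $\Phi$ consists of the nonnegative integer solutions of
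$$b_{22}\le b_{13},\qquad b_{22}+b_{32}\le b_{13}+b_{23},\qquad b_{31}+b_{32}\le b_{13}+b_{23},$$
$$b_{31}-b_{22}\le t_2\le b_{13}+b_{23}+b_{33}-b_{22}-b_{32},\qquad t_1\le t_2+b_{22}+b_{32}-b_{31}.$$

## 2.3 Matrices as Demazure Tableaux

The *column word* of a tableau lists its columns from left to right, each from bottom to top.

**Lemma 2.3.1.** *Let $W$ be the column word of the part of $T$ weakly to the right of column $c$. The number of entries $\ge m$ in column $c$ of $R(T)$ equals the greatest length of a strictly decreasing subsequence of $W$ whose terms are all $\ge m$.*

*Proof.* Each column is read in strictly decreasing order. Hence each pass in Theorem 1.4.1 removes the earliest weakly increasing subsequence of what remains of $W$. Call these subsequences $W_1,W_2,\dots$.

A strictly decreasing subsequence meets each $W_a$ at most once. If its terms are $\ge m$, then each $W_a$ that it meets ends in a letter $\ge m$. So its length is at most the number of entries in question.

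Conversely, every letter of $W_{a+1}$ was skipped during pass $a$, so it is preceded by a strictly larger letter of $W_a$. Let $a$ be maximal such that $W_a$ ends in a letter $\ge m$. Working backward from that letter produces a strictly decreasing subsequence of length $a$ with terms $\ge m$. The number of entries in question is at most $a$. ∎

We now use the alphabet $[2n]$. For $j\in[n]$ set $\bar j:=2n+1-j$, and call these letters *large*. Define
$$\delta:=(n,n-1,\dots,1,0,\dots,0),\qquad w_u:=\big(\overline{u(1)},\dots,\overline{u(n)},1,\dots,n\big)\in S_{2n}.$$

Given a nonnegative integer matrix $A$, choose an integer $L>|A|$ and set $\lambda:=L\delta$. Let $T_A$ be the filling of $\lambda$ whose $i$th row is weakly increasing, contains $A_{ij}$ copies of $\bar j$ for each $j$, and otherwise contains $i$'s. The large letters of row $i$ lie to the right of column $\lambda_{i+1}$. So each large letter is at the bottom of its column, and $T_A$ is semistandard. Comparing the two bracket rules gives
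$$e_{2n-j}T_A=T_{E_jA},\qquad f_{2n-j}T_A=T_{F_jA}\qquad(j\in[n-1]),\tag{2.1}$$
where either side is defined exactly when the other is.

**Lemma 2.3.2.** *We have $T_A\in\mathcal D_\lambda(w_u)$ if and only if $A\in\mathcal M_u$.*

*Proof.* One column is entrywise at most another of the same height if and only if, for every $m$, it has no more entries $\ge m$ than the other has. A column of height $p$ in $Y_\lambda(w_u)$ consists of large letters, and $\rho_{pq}$ of them are $\ge\bar q$. Thus $T_A\in\mathcal D_\lambda(w_u)$ if and only if, for all $p,q\in[n]$, each column of height $p$ in $R(T_A)$ has at most $\rho_{pq}$ entries $\ge\bar q$.

By Lemma 2.3.1, it suffices to check the leftmost column of height $p$, which is column $\lambda_{p+1}+1$. The large letters of the corresponding word $W$ are those of rows $p,p-1,\dots,1$. They appear in that order, and within each row they weakly increase. So the strictly decreasing subsequences with terms $\ge\bar q$ yield exactly the antidiagonals of nonzero entries of $A$ within $[p]\times[q]$. Now apply Theorem 1.3.1. ∎

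## 2.4 Convexity of the Image

Let $v:=w_{w_0}=(n+1,\dots,2n,1,\dots,n)$. It has the reduced word
$$\mathbf v:=(n,\dots,2,1;\ \ n+1,\dots,3,2;\ \ \dots;\ \ 2n-1,\dots,n+1,n).$$

**Lemma 2.4.1.** *There is a linear map $\sigma:\mathbb B\to\mathbb R^{n^2}$, independent of $L$, such that the $\mathbf v$-string of $T_B$ is $\sigma(B)$ for every $B\in\mathcal M_{w_0}$.*

*Proof.* The $p$th block of $\mathbf v$ applies $e_m$ for $m=n+p-1,\dots,p$. We show by induction on $p$ that this block converts each letter $n+p$ into the index of its row and changes nothing else. Call these letters *moving* until they have been converted. Since $B\in\mathbb B$, they lie in rows $p,\dots,n$.

Suppose $m>n$. No letter $m$ is present when $e_m$ is reached, so all moving letters are lowered by one.

Suppose $m\le n$. The moving letters now equal $m+1$ and lie in rows $\le m$. The only $m$'s are at the start of row $m$, and there are more than $\lambda_{m+1}$ of them. They match every $m+1$ in row $m+1$. The moving letters are read after all of the $m$'s, so they are unmatched. Again exactly the moving letters are lowered, and those in row $m$ stop moving.

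No moving letters remain after $m=p$, which completes the induction. The number of applications of $e_m$ in block $p$ is $\sum_{i\le\min(m,n)}B_{i,\,n+1-p}$. This is linear in $B$. ∎

**Proposition 2.4.2.** *There is a rational convex polyhedral cone $\mathcal C\subset\mathbb R^d$ such that $\Phi$ is a bijection from $\mathcal M_u$ onto $\mathcal C\cap\mathbb Z^d$.*

*Proof.* The transposition $s_{2n-j}$ exchanges $\bar j$ and $\overline{j+1}$, and $v(i)=\overline{w_0(i)}$ for $i\in[n]$. Hence $w_u=s_{2n-j_1}\cdots s_{2n-j_k}v$. Since $w_u$ has $k+n^2$ inversions,
$$\mathbf i:=(2n-j_1,\dots,2n-j_k,\ \mathbf v)$$
is a reduced word for it. Set $\Delta:=\Delta_{\mathbf i}(\delta)$ and
$$\mathcal C:=\{(t,B)\in\mathbb R^k\times\mathbb B:\ B\ge0,\ \ (t,\sigma(B))\in\mathbb R_{\ge0}\Delta\}.$$
This is a rational convex polyhedral cone.

Let $A\in\mathcal M_u$ and write $\Phi(A)=(t,B)$. By Lemma 2.3.2 and Theorem 1.5.1(i), raising $T_A$ along $\mathbf i$ ends at $T_\lambda$. By (2.1), the first $k$ steps lead to $T_B$. Thus $T_B\in\mathcal D_\lambda(v)$, and Lemma 2.3.2 applied to $w_0$ gives $B\in\mathcal M_{w_0}$. The $\mathbf i$-string of $T_A$ is therefore $(t,\sigma(B))$, and it lies in $L\Delta$. So $(t,B)\in\mathcal C$.

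Conversely, let $(t,B)\in\mathcal C\cap\mathbb Z^d$. Since $0\in\Delta$, we can choose an integer $L>|B|$ with $(t,\sigma(B))\in L\Delta$. By Theorem 1.5.1(ii), this point is the $\mathbf i$-string of some $T\in\mathcal D_\lambda(w_u)$. We recover $T$ from $T_\lambda$ by applying the corresponding lowering operators in reverse order. Those indexed by $\mathbf v$ produce $T_B$. By (2.1), the others produce $T_A$, where $A=F_{j_1}^{t_1}\cdots F_{j_k}^{t_k}B$. Then $A\in\mathcal M_u$ by Lemma 2.3.2, and $\Phi(A)=(t,B)$. ∎

## 2.5 Main Result Concerning Volume

Fix $x,y\in\mathbb Q^n$ such that $\theta_{ij}:=x_i-y_j>0$ for all $i,j$. Let $\theta_{\min}$ be the least of these numbers. Set $\theta(A):=\sum\theta_{ij}A_{ij}$. Applying $F_j$ adds $y_{j+1}-y_j$ to $\theta(A)$, regardless of the row in which it acts. Hence the linear function
$$\Theta(t,B):=\theta(B)+\sum_{r=1}^k t_r\,(y_{j_r+1}-y_{j_r})$$
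satisfies $\Theta(\Phi(A))=\theta(A)$. Define $Q:=\{z\in\mathcal C:\Theta(z)\le1\}$.

**Theorem 2.5.1.** *The set $Q$ is a convex polytope contained in $[0,1/\theta_{\min}]^d$, and*
$$\mathfrak S_u(x;y)=d!\ \mathrm{vol}(Q)\prod_{i,j\in[n]}(x_i-y_j).$$
*In particular, $|\mathcal P(u)|=d!\,\mathrm{vol}(Q)$ when $x=(1,\dots,1)$ and $y=0$.*

*Proof.* Each coordinate of $\Phi(A)$ lies between $0$ and $|A|\le\theta(A)/\theta_{\min}$. Since $\mathcal C$ is generated by its integer points, each coordinate of any $z\in\mathcal C$ lies between $0$ and $\Theta(z)/\theta_{\min}$. This proves the first assertion.

By Proposition 2.4.2, the number of integer points of $mQ$ equals the number of $A\in\mathcal M_u$ with $\theta(A)\le m$. The first number is $m^d\,\mathrm{vol}(Q)+O(m^{d-1})$.

For $P\in\mathcal P(u)$, the nonnegative real matrices that vanish on $P$ and satisfy $\theta\le1$ form a $d$-dimensional simplex. Its volume in its coordinate subspace is $\frac1{d!}\prod_{(i,j)\notin P}\theta_{ij}^{-1}$. Two distinct such simplices meet in dimension less than $d$. So the second number is
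$$\frac{m^d}{d!}\sum_{P\in\mathcal P(u)}\ \prod_{(i,j)\in[n]^2\setminus P}\theta_{ij}^{-1}+O(m^{d-1}).$$
Compare the leading terms and multiply by $d!\prod\theta_{ij}$. ∎

## 2.6 Previous Constructions

Toric degenerations express degrees of Schubert varieties as volumes of string polytopes [Ca, AB]. The relation between pipe dreams, Demazure modules and unions of faces of Gelfand–Tsetlin polytopes is developed in [KoM], [KST] and [Fu]. Lemma 2.3.2 is a form of that relation, proved here in the conventions we need. Descriptions of right keys close to Lemma 2.3.1 appear in [SY] and [LP]. Crystal operators on the standard monomials of matrix Schubert varieties are used in [PSY]. What matters for Chapter 3 is that $Q$ is convex and that the inverse of $\Phi$ can be computed quickly.

# Chapter 3. Counting and Sampling in Polynomial Time

## 3.1 Introduction

Section 3.2 supplies the data required by Theorem 1.6.1, without listing the facets of $Q$. Section 3.3 gives the approximation schemes. Section 3.4 converts approximate counting on a tree into exact sampling of its leaves, and Section 3.5 provides the two trees that we need.

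## 3.2 A Membership Test and an Inscribed Ball

**Lemma 3.2.1.** *An integer point $(t,B)\in\mathbb R^k\times\mathbb B$ lies in $\mathcal C$ if and only if it is nonnegative and passes the following test. Set $A^{(k)}:=B$. As $r$ runs from $k$ down to $1$, require that $E_{j_r}A^{(r)}$ be undefined and that $A^{(r-1)}:=F_{j_r}^{t_r}A^{(r)}$ be defined. Consequently, membership of a rational point in $Q$ can be decided in polynomial time.*

*Proof.* Every $\Phi(A)$ passes the test. Conversely, suppose that $(t,B)$ is nonnegative and passes. Raising $T_{A^{(0)}}$ along $\mathbf i$ leads first to $T_B$ and then to $T_\lambda$. So $A^{(0)}\in\mathcal M_u$ by Theorem 1.5.1(i) and Lemma 2.3.2, and $\Phi(A^{(0)})=(t,B)$.

To test a rational point $z$, check that $\Theta(z)\le1$, clear denominators, and apply the test. The integers involved may be exponentially large, so each bracket word is stored as a list of at most $2n$ run lengths. Matching takes $O(n)$ subtractions and comparisons. To apply $F_j^t$, remove a total of $t$ units from the unmatched runs of ")", working from the right, and transfer them to column $j$. This also takes $O(n)$ operations. No matrix entry ever exceeds $|B|$. ∎

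**Lemma 3.2.2.** *A rational ball of positive radius contained in $Q$ can be found in polynomial time.*

*Proof.* We exhibit $d$ linearly independent $0/1$ vectors in $\mathcal C$.

Consider a $0/1$ matrix whose support is an antidiagonal occupying the set of columns $J$. The operator $E_j$ is defined on it exactly when $j\in J$ and $j+1\notin J$. The operator $F_j$ is defined exactly when $j+1\in J$ and $j\notin J$. In that case it produces a matrix of the same kind with column set $s_jJ$.

For $i+j>n$, let $H_{ij}$ have ones at $(i,j),(i-1,j+1),\dots,(i+j-n,n)$. These matrices form a basis of $\mathbb B$. No operator $E_m$ is defined on any of them, so each $(0,H_{ij})$ lies in $\mathcal C$.

Now fix $r\in[k]$. Set $J:=\{j_r+1,\dots,n\}$ and $B:=H_{n,\,j_r+1}$. Set $t_a:=0$ for $a>r$. As $a$ runs from $r$ down to $1$, we choose $t_a\in\{0,1\}$ so that $A^{(a-1)}$ has column set $s_{j_a}\cdots s_{j_r}J$.

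To see that this is possible, put $\tau:=s_{j_{a+1}}\cdots s_{j_r}$, so that $A^{(a)}$ has column set $\tau J$. Reducedness gives $\tau^{-1}(j_a)<\tau^{-1}(j_a+1)$. Hence $j_a\in\tau J$ implies $j_a+1\in\tau J$. So $E_{j_a}A^{(a)}$ is undefined, and either $s_{j_a}$ fixes $\tau J$ or $F_{j_a}$ can be applied once. The resulting point passes the test of Lemma 3.2.1, and its last nonzero $t$-coordinate is $t_r=1$.

These $k$ points and the points $(0,H_{ij})$ form a basis $g_1,\dots,g_d$ of $\mathbb R^d$. The simplex with vertices $0$ and $g_a/\Theta(g_a)$ lies in $Q$. Its barycenter and its facet equations can be computed by Gaussian elimination. From these we obtain a positive rational lower bound for the distance from the barycenter to each facet. ∎

## 3.3 Approximate Counting

**Proposition 3.3.1.** *There is an FPRAS for $\mathfrak S_u(x;y)$, where the input consists of $u\in S_n$ and $x,y\in\mathbb Q^n$ with $x_i\ge y_j$ for all $i,j$.*

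*Proof.* A reduced word for $uw_0$ is found by sorting. If all the inequalities $x_i\ge y_j$ are strict, combine Theorem 2.5.1, Lemmas 3.2.1 and 3.2.2, and Theorem 1.6.1.

In general, use homogeneity to make $x$ and $y$ integral, and let $H:=\max(x_i-y_j)$. Let $Z(\eta)$ be the value obtained after adding $\eta$ to every $x_i$. This is a polynomial in $\eta$ with nonnegative integer coefficients, and $Z(1)\le(2H+2)^{n^2}$. For $\eta:=\frac\varepsilon4(2H+2)^{-n^2}$ we have $Z(0)\le Z(\eta)\le Z(0)+\varepsilon/4$.

Estimate $Z(\eta)$ with relative error $\varepsilon/4$. Return $0$ if the estimate is below $1/2$, and return the estimate otherwise. Since $Z(0)$ is a nonnegative integer, the answer has relative error at most $\varepsilon$ whenever the estimate succeeds. ∎

**Proposition 3.3.2.** *There is an FPRAS for $|\mathrm{Red}(u)|$.*

*Proof.* We may assume $\ell\ge1$. Set $N:=\lceil4n\ell/\varepsilon\rceil$. Let $u^+\in S_{N+n}$ fix $1,\dots,N$ and send $N+i$ to $N+u(i)$. Its reduced words are those of $u$ with $N$ added to each letter. By Theorem 1.2.1,
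$$\frac{\ell!}{N^\ell}\,|\mathcal P(u^+)|=\sum_{a\in\mathrm{Red}(u)}\ \prod_{r=1}^\ell\Big(1+\frac{a_r}N\Big).$$
Each product lies between $1$ and $e^{\varepsilon/4}$. So it suffices to estimate $|\mathcal P(u^+)|$ with relative error $\varepsilon/4$, using Proposition 3.3.1. ∎

## 3.4 A Lemma for Exact Sampling

The next lemma combines the rejection method of Jerrum, Valiant and Vazirani [JVV] with a brute force correction that is rarely invoked. Corrections of this kind are used in [GLMP]. We include a proof in the form that we need.

Suppose each input determines a rooted tree with the following properties, where "polynomial" refers to the size of the input.

- Nodes have descriptions of polynomial size, and the children of a node can be listed in polynomial time.
- The depth and the number of children of each node are at most a polynomial $h\ge1$.
- Each node has a positive weight $Z$, and the weight of an internal node is the sum of the weights of its children.
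- Leaf weights are rational and can be computed in polynomial time.

For a leaf $\zeta$, set $\pi(\zeta):=Z(\zeta)/Z(\text{root})$.

**Lemma 3.4.1.** *If there is an FPRAS for the node weights, then a leaf with distribution exactly $\pi$ can be generated in expected polynomial time.*

*Proof.* Set $\eta:=1/(4h+2)$. Call an estimate *accurate* if it is within a factor $e^{\eta}$ of the true weight. The FPRAS gives a routine that uses polynomially many random bits, returns a positive rational, and is accurate with probability at least $3/4$. We estimate a weight by the median of $K$ independent runs, where the odd number $K$ is chosen below. By Hoeffding's inequality the median is inaccurate with probability at most $e^{-K/8}$.

A *trial* proceeds as follows. Compute an estimate $\hat Z$ for the root. Descend from the root, estimating the weights of the children at each step and choosing a child with probability proportional to its estimate. Let $\zeta$ be the leaf reached, and let $p$ be the product of the probabilities of the choices made. Output $\zeta$ with probability $\min\{1,Z(\zeta)/(2\hat Zp)\}$, and otherwise output nothing. Choices with rational probabilities can be made exactly from fair bits in expected polynomial time. Let $q(\zeta)$ be the probability that a trial outputs $\zeta$.

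First imagine that each estimate is conditioned to be accurate. Then $p\ge e^{-2\eta h}\pi(\zeta)$, so $Z(\zeta)/(2\hat Zp)\le e^{1/2}/2<1$. This imagined trial outputs $\zeta$ with probability
$$Z(\zeta)\,\mathbb E\big[1/(2\hat Z)\big]=c\,\pi(\zeta),$$
where $c\ge1/4$ does not depend on $\zeta$. A trial uses at most $h^2+1$ estimates. Coupling the real and imagined trials gives
$$\Big|\frac{q(\zeta)}{c\,\pi(\zeta)}-1\Big|\le\gamma:=\frac{4(h^2+1)e^{-K/8}}{\min\pi}.$$
Our hypotheses imply that $\log(1/\min\pi)$ is polynomially bounded. When $\gamma<1$, the numbers
$$\kappa(\zeta):=\frac{\pi(\zeta)}{q(\zeta)}\ \min_{\zeta'}\frac{q(\zeta')}{\pi(\zeta')}$$
lie in $[1-2\gamma,1]$.

All of the $\kappa(\zeta)$ can be computed exactly in time $2^MK^{O(1)}$, where $M\ge1$ is a polynomial that does not depend on $K$. To do so, list all nodes. At each node, run the basic routine on all of its random strings to find its output distribution. The median takes values in the same set, and its distribution is given by binomial sums. Each $q(\zeta)$ is then a sum over the possible values of at most $h^2+1$ medians. The number of terms is at most exponential in a polynomial, independently of $K$. Finally, $\pi$ is found by summing the leaf weights.

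Choose a polynomial $K$ large enough that $2\gamma\le2^{-M}$. When a trial outputs $\zeta$, keep it at once with probability $1-2^{-M}$. In the remaining case, compute $\kappa(\zeta)$ and keep $\zeta$ with probability $1-2^M(1-\kappa(\zeta))$, which lies in $[0,1]$. Altogether $\zeta$ is kept with probability $\kappa(\zeta)$, at an expected extra cost that is polynomial.

One round therefore produces $\zeta$ with probability $q(\zeta)\kappa(\zeta)$, which is exactly proportional to $\pi(\zeta)$. It produces some leaf with probability at least $c(1-\gamma)\ge1/8$. Repeat independent rounds until a leaf is produced. ∎

## 3.5 Trees for Reduced Words and Pipe Dreams

For reduced words, the nodes are the initial segments $(a_1,\dots,a_r)$ of members of $\mathrm{Red}(u)$. The weight of such a node is $|\mathrm{Red}(s_{a_r}\cdots s_{a_1}u)|$. The leaves are the reduced words, each with weight $1$. Proposition 3.3.2 supplies the FPRAS.

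For pipe dreams we use Knutson's co-transition recursion [Kn], whose short proof we recall.

**Lemma 3.5.1.** *Suppose $u\ne w_0$, and let $i$ be minimal with $u(i)\ne n+1-i$. Let $u'$ range over the permutations of length $\ell+1$ obtained by exchanging $u(i)$ with some $u(b)$, where $i<b\le n$. Adding the cell $(i,u(i))$ is a bijection from $\mathcal P(u)$ onto the disjoint union of the sets $\mathcal P(u')$.*

*Proof.* Let $P\in\mathcal P(u)$. By induction on $r\le i$, the staircase rows above row $r$ consist of crossings, and the first elbow tile of row $r$ is in column $u(r)$. So pipe $i$ runs straight east to $(i,u(i))$ and then straight north. Note that $i+u(i)\le n$.

The other pipe in that tile entered from some row $b>i$, and it does not cross pipe $i$. Placing a crossing in the tile exchanges $u(i)$ and $u(b)$ and increases the length. The new word has $\ell+1$ letters, so it is reduced.

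Conversely, $u'$ agrees with $u$ before position $i$, and $u'(i)>u(i)$. So every member of $\mathcal P(u')$ has a crossing at $(i,u(i))$, between pipe $i$ and the pipe that exits column $u(i)$. Removing it leaves a pipe dream for $u$ with $\ell$ cells. ∎

The nodes of the second tree are the sequences $u=u_0,u_1,\dots,u_r$ produced by iterating this lemma. The weight of a node is $\mathfrak S_{u_r}(x;y)$ divided by the product of $x_i-y_j$ over the $r$ cells added so far. By the lemma, these weights are additive.

A leaf has $u_r=w_0$. It corresponds to the member $P$ of $\mathcal P(u)$ obtained by deleting the added cells from the staircase, and its weight is $\prod_{(i,j)\in P}(x_i-y_j)$. The depth is at most $\binom n2$. Proposition 3.3.1 supplies the FPRAS.

## 3.6 Main Result with a Discussion of Earlier Work

Combining Section 3.3 with Lemma 3.4.1 for the two trees of Section 3.5, we obtain:

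**Theorem 3.6.1.** *Let the input consist of an arbitrary permutation $u\in S_n$ and, where relevant, vectors $x,y\in\mathbb Q^n$.*

(i) *There is an FPRAS for the number of reduced words of $u$.*

(ii) *There is an FPRAS for $\mathfrak S_u(x;y)$ when $x_i\ge y_j$ for all $i,j$. In particular, there is one for $\mathfrak S_u(1,\dots,1)$.*

(iii) *An exactly uniform reduced word of $u$ can be generated in expected polynomial time.*

(iv) *When $x_i>y_j$ for all $i,j$, a reduced pipe dream $P$ of $u$ can be generated with probability exactly $\prod_{(i,j)\in P}(x_i-y_j)/\mathfrak S_u(x;y)$ in expected polynomial time.*

The earlier polynomial time methods known to us apply to restricted classes of permutations. For vexillary $u$, the Edelman–Greene correspondence [EG] reduces (i) and (iii) to standard tableaux of a single shape, where the hook walk [GNW] applies. The Schubert polynomial is then a flagged determinant [Wa]. For 321-avoiding $u$ there are analogous skew formulas [BJS].

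For general $u$, Anderson, Panova and Petrov [APP] compute $\mathfrak S_u(1,\dots,1)$ exactly using recurrences that have no polynomial time guarantee. They also run a Markov chain on the reduced bumpless pipe dreams of all permutations in $S_n$ together. That distribution differs from the one in (iv), where $u$ is fixed.

Our argument parallels the approximate counting of linear extensions through the volume of the order polytope [St1, DFK]. Narayanan [Na] used polytopes to estimate Littlewood–Richardson coefficients when the partitions are large enough for volume to approximate a lattice point count. No largeness hypothesis is needed here, because Theorem 2.5.1 is an exact identity.

Theorem 3.6.1 concerns evaluations of Schubert polynomials. It does not give an FPRAS for their individual coefficients or for evaluations of general key polynomials. We have not tried to optimize the exponents in the running times.
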